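\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Wit}{\operatorname{Wit}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\sm}{\setminus}

\title[Maximal hyperbolic actions]{Maximal Hyperbolic Actions of Mapping Class Groups and Homeomorphism Groups of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

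\begin{document}

\begin{abstract}
We describe the maximal general type actions of mapping class groups on Gromov hyperbolic spaces. Every general type action is dominated by one obtained by forgetting punctures, taking a hyperbolic graph of multicurves, and replacing some of its vertices by lines or horoballs. For the homeomorphism group of a closed surface, we construct a single hyperbolic graph that dominates every general type action not coming from the mapping class group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mapping class group $\Mod(S)$ of a connected, oriented, finite type surface acts on many hyperbolic spaces, the first being the curve graph \cite{MM}. Many others are graphs of multicurves. Vokes showed that the geometry of such a graph is governed by its \emph{witnesses}, the subsurfaces met by every vertex \cite{Vok}. Russell and Vokes then determined from the witnesses whether the graph is hyperbolic, relatively hyperbolic, or thick \cite{RV}. These results decide which of the familiar graphs are hyperbolic. They leave open whether $\Mod(S)$ has hyperbolic actions that see geometry invisible to all such graphs.

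We answer this question for arbitrary isometric actions of \emph{general type}, meaning those with two independent loxodromic elements. An action on $X$ \emph{dominates} an action on $X'$ if $d(x',fx')\le C\,d(x,fx)+C$ for some base points, some $C$, and all group elements $f$. Two actions are \emph{equivalent} if each dominates the other. A hyperbolic action is \emph{maximal} if it is equivalent to every hyperbolic action dominating it. We do not assume coboundedness, acylindricity, or continuity.

\begin{theorem}\label{thm:intro}
Let $\PMod(S)\le\Gamma\le\Mod(S)$. Every general type action of $\Gamma$ on a hyperbolic space is dominated by a maximal one. Up to equivalence, every maximal general type action is obtained in three steps:
\begin{enumerate}
\item forget a $\Gamma$-invariant set of punctures;
\item take a hyperbolic graph of multicurves on the resulting surface;
\item replace finitely many orbits of vertices by lines or horoballs.
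\end{enumerate}
\end{theorem}

If the first step leaves a surface of complexity at most one, the result is a Cayley graph of a virtually free group. The detailed statement is Theorem~\ref{thm:main}. It covers braid groups and pure braid groups, whose centers have bounded orbits in any general type action.

The key is to define witnesses for an arbitrary action: they are the subsurfaces $Y$ for which the classes supported in $Y$ have unbounded orbits. The dividing line found by Russell and Vokes turns out to decide which sets of witnesses occur.

\begin{corollary}\label{cor:thick}
Let $\G(S)$ be a hierarchical graph of multicurves in the sense of \cite{RV}, with $S$ of complexity at least two. Its witnesses are the witnesses of a general type action of $\Mod(S)$ with unbounded point-pushing subgroups if and only if $\G(S)$ is not thick.
\end{corollary}

For closed surfaces and punctured spheres, the maximal actions can be listed using Euler characteristic.

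\begin{corollary}\label{cor:half}
Let $S$ be closed of genus at least $2$, or a sphere with at least $5$ punctures. Consider the graph of multicurves whose witnesses are the subsurfaces of positive complexity all of whose complementary components $V$ satisfy $|\chi(V)|<\frac12|\chi(S)|$.
\begin{itemize}
\item If $\chi(S)$ is odd, this graph dominates every general type action of $\Mod(S)$. For the five-punctured sphere it is equivalent to the pants graph.
\item If $\chi(S)$ is even, the maximal general type actions are exactly those obtained from this graph by choosing a line or the horoball for each orbit of multicurves that cut $S$ into two homeomorphic halves other than pairs of pants. There are continuum many.
\end{itemize}
\end{corollary}

Our second theorem concerns the group $\Homeo(S)$ of orientation-preserving homeomorphisms, with identity component $\Homeo_0(S)$. Let $\G^\dagger(S)$ be the Cayley graph of $\Homeo(S)$ in which the homeomorphisms supported in half of $S$ have been coned off; see Section~\ref{sec:homeo}.

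\begin{theorem}\label{thm:homeo}
Let $S$ be closed of positive genus. Then $\G^\dagger(S)$ is hyperbolic, and the action of $\Homeo_0(S)$ on it is of general type. Every general type action of $\Homeo(S)$ on a hyperbolic space is either dominated by $\G^\dagger(S)$ or equivalent to one that factors through $\Mod(S)$.
\end{theorem}

For the torus, $\G^\dagger(S)$ is equivalent to the fine curve graph of Bowden, Hensel and Webb \cite{BHW}. In higher genus it is strictly larger.

The domination order was introduced by Abbott, Balasubramanya and Osin \cite{ABO}. The curve graph is the largest acylindrical action of $\Mod(S)$ \cite{ABD}, but Abbott and Rasmussen showed that there is usually no largest hyperbolic action \cite{AR}. They also used commutation to show that loxodromic elements with suitably displaceable support force an action to be lineal. Horbez, Qing and Rafi used non-displaceable subsurfaces to decide which big mapping class groups have non-elementary continuous actions \cite{HQR}. Section~\ref{sec:thick} combines this kind of commutation argument with the configurations of subsurfaces studied in \cite{RV}. Section~\ref{sec:admissible} is modeled on isolated orthogonality \cite{Rus} and on induced actions \cite{AHO}. The sweeping argument in Section~\ref{sec:homeo} is inspired by unicorn and bicorn paths \cite{HPW,Ras}. Other hyperbolic spaces for surface homeomorphisms are built in \cite{JL}.

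Our results do not classify the actions lying below the maximal ones. They also do not apply to $\Homeo_0(S)$ alone, or to arbitrary finite index subgroups of $\Mod(S)$, which have many more actions \cite{BBF}.

\section{Preliminaries}

\subsection{Actions on hyperbolic spaces}

Hyperbolic spaces are geodesic. Given an action of $G$ on $X$ and a base point $x$, put $\ell_X(f)=d(x,fx)$. A subset of $G$ is \emph{bounded} if $\ell_X$ is bounded on it. The limit set of a subgroup $A$ is denoted $\Lambda(A)$.

We use Gromov's classification, as in \cite[Section 3]{CCMT}. An unbounded group has non-empty limit set. It is \emph{horocyclic} if it has one limit point, and then it has no loxodromic elements. It is \emph{lineal} if it has two limit points. It is of general type exactly when it has no finite orbit in $\partial X$. A group fixing a boundary point has a Busemann quasimorphism, which is bounded exactly when there are no loxodromic elements. A hyperbolic action dominating one of general type is of general type.

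\begin{lemma}\label{lem:basic}
Let $G$ act on a hyperbolic space $X$.
\begin{enumerate}
\item If $A,B\le G$ are unbounded and commute, then $\Lambda(A)=\Lambda(B)$, this set has one or two points, and $AB$ is horocyclic or lineal.
\item If $G$ is of general type, a normal subgroup preserving a finite non-empty subset of $\partial X$ is bounded.
\item If $N\lhd G$ is bounded, the action is equivalent to a hyperbolic action that factors through $G/N$.
\item If $G$ is horocyclic and $B$ is a bounded generating set, then $\ell_X(f)\le C\log(2+|f|_B)$ for some $C$.
\item A lineal action is equivalent to any lineal action dominating it.
\end{enumerate}
\end{lemma}

\begin{proof}
An unbounded group has at most two boundary points with finite orbit, since fixing three gives a bounded orbit. Such a point lies in the limit set. Indeed, it is an endpoint of every loxodromic element; and a horocyclic group with a second finite orbit would virtually preserve a quasi-line, and so contain a loxodromic element.

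(1) Each $b\in B$ moves all points of $Ax$ by the same distance, so it fixes $\Lambda(A)$ pointwise. Thus $\Lambda(A)\subseteq\Lambda(B)$ has at most two points, and equality follows by symmetry. If there are two points, $AB$ is lineal. If there is one, the Busemann quasimorphism is bounded on $A$ and on $B$, hence on $AB$.

(2) Otherwise the points with finite orbit under that subgroup would form a finite non-empty $G$-invariant set.

(3) The union $Q$ of the geodesics between points of $Gx$ is quasi-convex, and the $N$-orbits in $Q$ are uniformly bounded. Join the points of $Q$ at distance at most a large constant, and take the quotient of this graph by $N$.

(4) A Busemann function is bounded on $Gx$, and has size $\ell_X(f)/2-O(1)$ at the midpoint of $[x,fx]$. A word for $f$ gives a path of length $O(|f|_B)$ near $Gx$. This path comes within $O(\log(2+|f|_B))$ of the midpoint \cite[III.H.1.6]{BH}.

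(5) Let $t$ be loxodromic in the dominated action, and so in both. Every element is $t^nu$ with $u$ in a set bounded in the dominating action, and so in both. Both lengths are therefore comparable to $|n|$.
\end{proof}

\subsection{Surfaces and mapping class groups}

Let $S$ have genus $g$, $p$ punctures, and complexity $\xi(S)=3g-3+p$. Fix a group $\Gamma$ with $\PMod(S)\le\Gamma\le\Mod(S)$.

Outside Section~\ref{sec:homeo}, subsurfaces are connected, have essential non-peripheral boundary, and are considered up to isotopy. We allow annuli, pairs of pants, and $S$ itself. An annulus is disjoint from itself, and a subsurface both contains and is disjoint from the annuli around its boundary curves. A subsurface is \emph{co-connected} if its complement is non-empty and connected. We write $\Gamma_Y$ for the group of elements of $\Gamma$ supported in $Y$.

For a puncture $\rho$, the \emph{point-pushing subgroup} $K_\rho\lhd\PMod(S)$ is the kernel of the map forgetting $\rho$. By the Birman exact sequence, the kernel of the map forgetting a set $\Pi$ of punctures is the product of the $K_\rho$ with $\rho\in\Pi$.

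\subsection{Graphs with prescribed witnesses}

Assume $\xi(S)\ge2$.

\begin{definition}
A \emph{witness system} is a $\Gamma$-invariant set $\A$ of subsurfaces that contains $S$, is closed under enlargement, and has the property that each pair of pants in $\A$ contains an annulus in $\A$. It is \emph{admissible} if any two disjoint co-connected members are complements of each other.
\end{definition}

There are finitely many witness systems. For an unbounded action of $\Gamma$ on $X$, let $\Wit(X)$ be the set of $Y$ with $\Gamma_Y$ unbounded. This is a witness system, since the group supported in a pair of pants is virtually generated by commuting boundary twists.

Given $\A$, choose orbit representatives $Y_1,\dots,Y_k$ for the subsurfaces not in $\A$. Let $\G_\A$ be the Cayley graph of $\Gamma$ with respect to the union of a finite generating set and the groups $\Gamma_{Y_j}$. Write $|\cdot|_\A$ for its word length. By construction, $\G_\A$ dominates every action with $\Wit(X)\subseteq\A$.

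Fix a marking $\mu$. For a subsurface $U$ other than a pair of pants, let $d_U(f,h)$ be the distance between the projections of $f\mu$ and $h\mu$ to the curve graph of $U$.

\begin{theorem}[{\cite{Vok,Kop,BHS17}}]\label{thm:df}
For every sufficiently large $\sigma$, the length $|f^{-1}h|_\A$ is comparable, up to additive and multiplicative constants, to the sum of those terms $d_U(f,h)$, $U\in\A$, that are at least $\sigma$. If no two members of $\A$ are disjoint, then $\G_\A$ is hyperbolic.
\end{theorem}

In the language of \cite[Proposition 2.4]{BHS17}, $\G_\A$ is the factored space in which the subsurfaces outside $\A$ are coned off. The theorem consists of its distance formula and the rank one criterion for hyperbolicity; see also \cite[Section 1]{Kop}. In particular $\Wit(\G_\A)=\A$, and $\G_\A$ is equivalent to any hierarchical graph of multicurves with witnesses $\A$.

\subsection{Statement of the classification}

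In Section~\ref{sec:admissible} we associate \emph{standard spaces} to each admissible system, by choosing lines or horoballs. When $\xi(S)\le1$, the group $\Gamma$ is virtually free and the standard space is its Cayley graph for a finite generating set.

\begin{theorem}\label{thm:main}
Let $\PMod(S)\le\Gamma\le\Mod(S)$.
\begin{enumerate}
\item If $\xi(S)\ge2$, the witness systems of general type hyperbolic actions in which every $K_\rho$ is unbounded are exactly the admissible systems.
\item Every general type hyperbolic action is dominated by a maximal one.
\item Every maximal general type action is equivalent to the action on a standard space for a surface obtained by forgetting a $\Gamma$-invariant set of punctures.
\end{enumerate}
\end{theorem}

Necessity in (1) is Proposition~\ref{prop:adm}. The other assertions are proved in Section~\ref{sec:admissible}.

\section{The non-admissible case}\label{sec:thick}

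Two disjoint witnesses with room between them force a normal subgroup to preserve a finite set at infinity. The two cases in the proof correspond to the two sources of thickness in \cite{RV}.

\begin{proposition}\label{prop:adm}
Let $\xi(S)\ge2$, and let $\Gamma$ have a general type action on a hyperbolic space $X$ in which every $K_\rho$ is unbounded. Then $\Wit(X)$ is admissible.
\end{proposition}

\begin{proof}
Suppose $Z,W\in\Wit(X)$ are disjoint and co-connected but not complementary. Each component of the region between them meets both $Z$ and $W$. Hence $S\sm W$ is built from $Z$ by attaching a non-empty sequence of $1$-handles and once-punctured collars. Read backwards, the sequence builds $S\sm Z$ from $W$ in the same way. After enlarging $W$ we may assume there is only one attachment. The enlarged $W$ still has essential boundary, since each boundary curve is non-separating or separates $Z$ from the original $W$.

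By Lemma~\ref{lem:basic}(1), $\Lambda=\Lambda(\Gamma_Z)=\Lambda(\Gamma_W)$ is finite and non-empty. Its stabilizer $H\le\Gamma$ contains the stabilizers of $Z$ and of $W$.

\emph{Case 1: the attachment is a $1$-handle.} If both its feet lie on one component of $\partial Z$, then the dual handle joins two components of $\partial W$. After exchanging $Z$ and $W$ if needed, the handle therefore joins two components of $\partial Z$.

Call a curve \emph{transversal} if it crosses $\partial Z$ exactly twice, in different components. The core of the handle extends to a transversal curve disjoint from $W$, whose Dehn twist lies in $H$. As $Z$ and $S\sm Z$ are connected, the change of coordinates principle shows that the stabilizer of $Z$ in $\PMod(S)$ is transitive on transversal curves. So $H$ contains the twists about all transversal curves and about all curves disjoint from $\partial Z$.

These twists generate $\PMod(S)$, because the standard generating curves can be placed so that each is of one of the two kinds \cite[proof of Theorem 4.1]{RV}. Explicitly, draw the holes of $S$ in a row. Let $\partial Z$ consist of a meridian below one hole, the curves joining the consecutive holes from there to the same or a later hole, and a meridian above that last hole. Place the punctures between parallel copies of the last meridian. The only generating curves crossing $\partial Z$ are those encircling these holes, and they are transversal. Thus $\PMod(S)$ preserves $\Lambda$, which is impossible in a general type action.

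\emph{Case 2: the attachment is a collar with puncture $\rho$.} Regard $\rho$ as a marked point, and let $\gamma$ be a loop based at $\rho$ that avoids the other punctures and is transverse to $\partial Z$. Choose an isotopy $\phi_t$, fixing the other punctures, with $\phi_0=\mathrm{id}$ and $\phi_t(\gamma(t))=\rho$. The resulting classes $\phi_1$ make up $K_\rho$.

When $\gamma(t)\notin\partial Z$, let $Y_t$ be the side of $\phi_t(\partial Z)$ not containing $\rho$. It is co-connected, and has the same genus, number of boundary curves, and punctures as either $Z$ or $W$. So it is a $\PMod(S)$-translate of one of them, and lies in $\Wit(X)$. The isotopy class of $Y_t$ changes only when $\gamma$ crosses $\partial Z$, and the subsurfaces before and after a crossing are disjoint. By Lemma~\ref{lem:basic}(1), $\Lambda(\Gamma_{Y_t})$ is constant. Since $Y_0=Z$ and $Y_1=\phi_1(Z)$, the group $K_\rho$ preserves $\Lambda$. Lemma~\ref{lem:basic}(2), applied to $\PMod(S)$, shows that $K_\rho$ is bounded, a contradiction.
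\end{proof}

\section{The admissible case}\label{sec:admissible}

Fix an admissible system $\A$, with $\xi(S)\ge2$. A \emph{wall} is a multicurve whose complement has two components, called its \emph{sides}, which both belong to $\A$ and both border every curve of the multicurve. A non-separating annulus is co-connected and disjoint from itself, so none lies in $\A$. Every complementary pair in $\A$ therefore defines a wall.

Let $m_1,\dots,m_r$ represent the orbits of walls, and let $P_i$ be the stabilizer of $m_i$. The groups supported in the two sides commute, and their product has finite index in $P_i$.

\subsection{Walls are isolated}

\begin{lemma}\label{lem:walls}
A member $U$ of $\A$ lies in a side of a wall if and only if it is disjoint from a member of $\A$. This wall is unique.
\end{lemma}

\begin{proof}
If $U$ is disjoint from $U'\in\A$, the component $V$ of $S\sm U$ containing $U'$ and its complement are the sides of a wall. The converse is clear.

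Suppose $U\subseteq Z$, where $Z$ and $Z'$ are the sides of a wall. Let $V$ be the component of $S\sm U$ containing $Z'$. Then $S\sm V$ and $Z'$ are disjoint co-connected members of $\A$, so $V=Z'$. Thus each wall with $U$ in a side bounds a component of $S\sm U$ belonging to $\A$. Two such components are disjoint and co-connected, hence complementary, and they define the same wall.
\end{proof}

Let $\Sf$ consist of the members of $\A$ that are disjoint from no member of $\A$. This is a witness system without annuli, pairs of pants, or disjoint members. Let $\widehat\G$ be obtained from $\G_\A$ by adding, for each coset $fP_i$, a cone vertex adjacent to all of its elements. The cone vertices correspond to the walls.

\begin{lemma}\label{lem:hat}
The graph $\widehat\G$ is equivalent to $\G_\Sf$, and is hyperbolic.
\end{lemma}

\begin{proof}
If $Y\notin\Sf$, then either $Y\notin\A$ or, by Lemma~\ref{lem:walls}, $\Gamma_Y$ stabilizes a wall. So $\Gamma_Y$ is bounded in $\widehat\G$. Conversely $\Sf\subseteq\A$, and each $P_i$ is bounded in $\G_\Sf$ because the sides of walls are not in $\Sf$. Now apply Theorem~\ref{thm:df}.
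\end{proof}

\begin{lemma}\label{lem:angle}
For every $L$ there is $R$ with the following property. If an embedded circuit in $\widehat\G$ of length at most $L$ passes from $f$ to $h$ through a cone vertex, then $|f^{-1}h|_\A\le R$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:df}, it suffices to bound $d_U(f,h)$ in terms of $L$ for every $U\in\A$ other than a pair of pants.

If $f'$ and $h'$ are adjacent to the cone vertex of a wall $m'$, then $f'\mu$ and $h'\mu$ have uniformly bounded intersection with $m'$. So $d_U(f',h')$ is uniformly bounded unless $U$ lies in a side of $m'$. This settles the case where $U$ does not lie in a side of the wall $m$ of the given cone vertex.

If $U$ lies in a side of $m$, follow the rest of the circuit from $f$ to $h$. Each step is an edge of $\G_\A$ or passes through the cone vertex of a wall $m'\ne m$. An edge changes the projection to $U$ boundedly by Theorem~\ref{thm:df}. So does a passage through $m'$, since $U$ lies in no side of $m'$ by Lemma~\ref{lem:walls}.
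\end{proof}

\subsection{Standard spaces}

A connected graph is hyperbolic exactly when it satisfies a linear isoperimetric inequality \cite[III.H.2.7, III.H.2.9]{BH}. So we may fix $L$ such that each closed path of length $n$ in $\widehat\G$ is a product of at most $Ln$ conjugates of embedded circuits of length at most $L$. Take $R$ from Lemma~\ref{lem:angle}, large enough that each set
\[B_i=\{f\in P_i: |f|_\A\le R\}\]
generates the finitely generated group $P_i$.

\begin{definition}
A \emph{filling} of $m_i$ is a connected hyperbolic graph $X_i$, with a base vertex $x_i$ and an action of $P_i$ in which $B_i$ is bounded. A \emph{line} is a filling on which $P_i$ acts coboundedly and which is quasi-isometric to $\mathbb R$. \emph{The horoball} is the combinatorial horoball over the Cayley graph of $(P_i,B_i)$.

Given fillings, form a graph $\Hs$ from $\widehat\G$ by replacing the cone vertex of each coset $fP_i$ by a copy $fX_i$ of $X_i$, and joining $fh$ to $fhx_i$ for $h\in P_i$. We call $\Hs$ a \emph{standard space} if every filling is a line or the horoball.
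\end{definition}

The horoball is hyperbolic, and the displacement of $f$ in it is comparable to $\log(2+|f|_{B_i})$ \cite[Section 3]{GM}.

\begin{proposition}\label{prop:hyp}
The graph $\Hs$ is hyperbolic, and the action of $P_i$ on $\Hs$ is equivalent to its action on $X_i$. The action of $\Gamma$ is of general type, and every $K_\rho$ is unbounded.
\end{proposition}

\begin{proof}
Let $c$ be a closed path of length $n$ in $\Hs$. Collapsing the copies of the fillings gives a closed path in $\widehat\G$. If this is constant, $c$ lies in one filling and has linear area. Otherwise it bounds a van Kampen diagram $D$ with at most $Ln$ faces, each labeled by an embedded circuit of length at most $L$.

Consider a vertex $v$ of $D$ labeled by a cone vertex. Two consecutive edges at $v$ determine two vertices in the corresponding filling. If the corner between these edges lies in a face, the two vertices are at distance at most a constant $R'$, by Lemma~\ref{lem:angle} and the boundedness of $B_i$. If the corner lies outside $D$, they are joined by a subpath of $c$. Going around $v$ gives a closed path $c_v$ in the filling, and
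\[\sum_v |c_v|\le (L^2R'+1)n.\]
The faces of $D$ now lift to closed paths of length at most $L(1+R')$ in $\Hs$. The path $c$ is a product of conjugates of these lifts and of the $c_v$. As each $c_v$ has linear area in its filling, $\Hs$ satisfies a linear isoperimetric inequality.

Next take a path of length $n$ in $\Hs$ from $1$ to $f\in P_i$. Close up its image in $\widehat\G$ through the cone vertex of $P_i$, and form a diagram as above. The other corners at the closing vertex give a path of length $O(n)$ in $X_i$ from $x_i$ to $fx_i$. The reverse estimate is immediate.

Finally, $\Hs$ dominates $\G_\Sf$, and hence the curve graph. So the action is of general type. Each $K_\rho$ contains a pseudo-Anosov class \cite{Kra}, and is therefore unbounded.
\end{proof}

\begin{proposition}\label{prop:dom}
Let $\Gamma$ act on a hyperbolic space $X$ with $\Wit(X)\subseteq\A$. Suppose each $P_i$ is bounded, horocyclic, or lineal. Then $X$ is dominated by a standard space for $\A$. For lineal $P_i$ one may use any line equivalent to the action of $P_i$ on $X$, and for the other $P_i$ the horoball.
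\end{proposition}

\begin{proof}
The generators of $\G_\A$ are bounded in $X$, and hence so is each $B_i$. If $P_i$ is lineal, its Cayley graph with respect to $\{f\in P_i:\ell_X(f)\le C\}$, for large $C$, is a line equivalent to its action on $X$. Otherwise the horoball dominates its action on $X$, by Lemma~\ref{lem:basic}(4). A path in $\Hs$ between elements of $\Gamma$ consists of edges of $\G_\A$ and excursions into fillings. Adding the estimates for these pieces gives $\ell_X\le C'\ell_\Hs$.
\end{proof}

If $\Wit(X)=\A$, the hypothesis on the $P_i$ holds automatically, by Lemma~\ref{lem:basic}(1).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
To finish (1), let $\A$ be admissible and use the horoball for every wall. Subsurfaces outside $\A$ are not witnesses of $\Hs$, and members of $\Sf$ are witnesses by Lemma~\ref{lem:hat}. Any other $Y\in\A$ can be translated so that $\Gamma_Y\le P_i$. This group is unbounded for $|\cdot|_\A$, hence for $|\cdot|_{B_i}$, hence in the horoball, and hence in $\Hs$ by Proposition~\ref{prop:hyp}. So $\Wit(\Hs)=\A$.

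Now let $X$ be of general type, and let $\Pi(X)$ be the set of punctures $\rho$ with $K_\rho$ bounded. This set is $\Gamma$-invariant. Let $\bar S$ be the surface obtained by forgetting it, and $\bar\Gamma$ the image of $\Gamma$ in $\Mod(\bar S)$. The kernel of $\Gamma\to\bar\Gamma$ is virtually a finite product of bounded groups, so it is bounded. By Lemma~\ref{lem:basic}(3), we may regard $X$ as a $\bar\Gamma$-space, and the remaining point-pushing subgroups are unbounded. If $\xi(\bar S)\le1$, the Cayley graph of $\bar\Gamma$ dominates $X$. Otherwise Propositions~\ref{prop:adm} and~\ref{prop:dom} give a standard space for $\Wit(X)$ that dominates $X$.

Among the hyperbolic actions dominating $X$, choose $X'$ so that first $\Pi(X')$ is minimal, then $\Wit(X')$ is maximal, and then the number of lineal $P_i$ is maximal. Let $\Hs$ be the standard space just constructed for $X'$, and suppose $X''$ dominates $\Hs$. Under domination $\Pi$ can only shrink, the witness system can only grow, and loxodromic elements remain loxodromic. So $X''$ and $X'$ have the same $\Pi$, the same witnesses, and the same lineal wall stabilizers. These lineal actions are equivalent, by Lemma~\ref{lem:basic}(5). Hence $\Hs$ dominates $X''$, by Proposition~\ref{prop:dom} or, in complexity at most one, because it is the Cayley graph. Thus $\Hs$ is maximal, which proves (2) and (3).
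\end{proof}

Theorem~\ref{thm:intro} follows, since $\widehat\G$ is equivalent to a hyperbolic graph of multicurves with witnesses $\Sf$.

\section{The case of homeomorphism groups}\label{sec:homeo}

Let $S$ be closed of genus $g\ge1$, and put $G=\Homeo(S)$. In this section subsurfaces are compact, may have inessential boundary, and are \emph{not} taken up to isotopy. We write $G_V$ for the group of homeomorphisms supported in $V$.

\subsection{Halves and witnesses}

A \emph{half} is a subsurface $Z$ such that $Z$ and its complement are connected and $\chi(Z)=1-g$. The two sides are then homeomorphic. A \emph{witness} is a connected subsurface contained in no half.

Every connected, co-connected subsurface with $\chi\ge1-g$ can be enlarged to a half, by adding handles and possibly a pair of pants. We use three consequences.
\begin{itemize}
\item Discs and annuli are not witnesses.
\item Any two witnesses intersect. Otherwise they lie in complementary connected subsurfaces, one of which has $\chi\ge1-g$.
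\item Removing a small disc from a witness leaves a witness, since halves have essential boundary.
\end{itemize}

Fix a piecewise linear (PL) structure on $S$, and PL representatives $Z_1,\dots,Z_k$ for the orbits of halves. By fragmentation \cite{EK}, there is a uniform neighborhood $\Omega$ of the identity whose elements are products of boundedly many homeomorphisms supported in discs from a fixed finite cover. So the groups $G_{Z_j}$ and a finite set $F$ of PL homeomorphisms generate $G$. Define $\G^\dagger(S)$ to be the resulting Cayley graph. Then $\Omega$ is bounded, and so is $G_V$ for each connected $V$ that is not a witness.

\begin{proposition}\label{prop:homeodom}
If $G$ has a general type action on a hyperbolic space $X$ with $\Homeo_0(S)$ unbounded, then $\G^\dagger(S)$ dominates $X$.
\end{proposition}

\begin{proof}
It suffices to show that $G_Z$ is bounded for each half $Z$. Choose a translate $Z'$ disjoint from $Z$. If $G_Z$ is unbounded, Lemma~\ref{lem:basic}(1) shows that every $f$ with $f(Z)\cap Z'=\emptyset$ preserves the finite set $\Lambda(G_Z)=\Lambda(G_{Z'})$. These $f$ form a neighborhood of the identity, so $\Homeo_0(S)$ preserves this set. This contradicts Lemma~\ref{lem:basic}(2).
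\end{proof}

\subsection{Blocking graphs}

A \emph{graph} in $S$ is a finite PL $1$-complex without isolated points. It is an \emph{$n$-graph} if it is a union of at most $n$ arcs meeting only at endpoints. It is \emph{blocking} if it meets every witness.

\begin{lemma}\label{lem:stab}
The stabilizer of a blocking graph $K$ is bounded in $\G^\dagger(S)$.
\end{lemma}

\begin{proof}
A finite index subgroup preserves each maximal edge and each circle of $K$, with orientation. Let $f$ lie in this subgroup. After composing with boundedly many homeomorphisms supported in fixed discs and annuli, $f$ fixes $K$ pointwise. It then lifts to a homeomorphism of $S$ cut along $K$ that is the identity on the boundary.

Identify the cut surface with the complement of a regular neighborhood $N$ of $K$, and extend the lift by the identity on $N$ to obtain $\tilde f\in G$. No component of the cut surface is a witness, so $\tilde f$ lies in a fixed bounded set. The map $\pi\colon S\to S$ collapsing $N$ onto $K$ satisfies $f\pi=\pi\tilde f$, and is a uniform limit of homeomorphisms $\pi_j$. There is $j_0$, independent of $f$, with $\pi_j\in\Omega\pi_{j_0}$ for $j\ge j_0$. For large $j$ we also have $f\pi_j\in\Omega\pi_j\tilde f$. Hence $f$ lies in a fixed bounded set.
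\end{proof}

Choose a representative $K_*$ for each $G$-orbit of blocking graphs. If $K=fK_*$, call $f$ a \emph{location} of $K$. There are finitely many orbits of $n$-graphs, and of nested pairs of $n$-graphs. So Lemma~\ref{lem:stab} gives the following:
\begin{equation}\label{eq:nested}
\text{nested blocking $n$-graphs have close locations.}
\end{equation}
Here and in the next two lemmas, ``close'' and ``boundedly many'' refer to bounds depending only on $n$ and our fixed choices.

\begin{lemma}\label{lem:close}
Let $L$ be an $n$-graph, and let $E$ be one of the following:
\begin{enumerate}
\item the interior of a PL subsurface $V$ containing no witness, such that $\partial V$ has at most $n$ components and meets $L$ in at most $n$ points;
\item a non-blocking graph such that $E$ and $E\cap L$ each have at most $n$ components.
\end{enumerate}
Then any two blocking $n$-graphs in $E\cup L$ have close locations.
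\end{lemma}

\begin{proof}
(1) Let $K\subseteq E\cup L$ be a blocking $n$-graph, and put $M=\partial V\cup(L\sm E)$. A witness missing $M$ would lie in $V$ or would miss $K$. So $M$ is blocking. Outside $E$ the graph $K$ lies in $L$, so $K\cup M$ has boundedly many edges. By \eqref{eq:nested}, the locations of $K$ and $M$ are close.

(2) Take a thin regular neighborhood $N$ of $E$. Let $U$ be the component of $S\sm N$ containing a witness, and put $V=S\sm U$. Since witnesses intersect, $V$ contains none. It has at most $n$ components and $U$ is connected, so $\partial V$ has at most $n+g$ components. The graph $L$ meets $\partial N$ once for each direction in which it leaves $E\cap L$, hence boundedly many times. Now apply (1).
\end{proof}

\begin{lemma}\label{lem:select}
Let $A$ and $B$ be connected or empty $n$-graphs with $A\cup B$ blocking. There is a graph $B'\subseteq B$ such that $A\cup B'$ is blocking, $B'$ and $A\cup B'$ have boundedly many edges, and $A\cap B'$ has boundedly many points.
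\end{lemma}

\begin{proof}
If $A$ and $B$ are disjoint, take $B'=B$. Otherwise begin with the closures of those components of $B\sm A$ that contain a vertex of $B$. The other components are disjoint open arcs with ends on $A$. We add some of these one at a time, keeping the union with $A$ connected.

Suppose the current union is not blocking, and let $U$ be the complementary component containing a witness. Then $\chi(U)<0$. Also $\chi(U)\ge1-2g$, because $S\sm U$ is connected. If each remaining arc in $U$ cut off a disc, the witness could be isotoped off all of them, and $A\cup B$ would not be blocking. So some arc is essential in $U$. Adding it cuts $U$ into pieces of Euler characteristic at least $\chi(U)+1$. The process therefore stops after at most $2g-1$ steps.
\end{proof}

\subsection{Hyperbolicity}

We use the following criterion.

\begin{theorem}[{\cite[Proposition 3.1]{Bow}}]\label{thm:guess}
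Suppose that to each pair of vertices $x,y$ of a connected graph is associated a connected subgraph $\Ls(x,y)$ containing $x$ and $y$. Suppose that, for some $h$, each $\Ls(x,y)$ lies in the $h$-neighborhood of $\Ls(x,z)\cup\Ls(z,y)$ for all $z$, and has diameter at most $h$ when $d(x,y)\le1$. Then the graph is hyperbolic.
\end{theorem}

\begin{proposition}\label{prop:finehyp}
The graph $\G^\dagger(S)$ is hyperbolic.
\end{proposition}

\begin{proof}
Let $K_0$ be a spine in the interior of $Z_1$. It is connected, and it is blocking because every compact subset of its complement lies in a half. Shrink $\Omega$ so that $\Omega K_0$ lies in the interior of $Z_1$.

Consider the Cayley graph of the group of PL homeomorphisms with respect to the PL elements of $F\cup\Omega\cup\bigcup_jG_{Z_j}$. Any word in $\G^\dagger(S)$ can be approximated letter by letter by PL generators, with final error in $\Omega$. So this graph is quasi-isometric to $\G^\dagger(S)$, and we work with it.

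Sweep out $K_0$ by an increasing family $K_0(s)$, $s\in\mathbb R$, of connected subgraphs. The family is empty for $s\le0$, grows continuously along one edge at a time, and equals $K_0$ for $s\ge1$. For a PL homeomorphism $x$, put $x(s)=xK_0(s)$. These are all $n_0$-graphs for some $n_0$. Let $n_1\ge n_0$ be the bound from Lemma~\ref{lem:select} for $n=n_0$.

For a pair $x,y$, consider the set of $(s,t)$ such that $x(s)\cup y(t)$ is blocking. It is closed, because a witness can be pushed off a point and has positive distance from any disjoint graph. It is preserved by increasing either coordinate. Each line $s-t=c$ therefore has a first point in this set, depending continuously on $c$. Call these points \emph{thresholds}. Let $\Ls(x,y)$ be the set of locations of blocking $n_1$-graphs contained in $x(s)\cup y(t)$, over all thresholds $(s,t)$. By Lemma~\ref{lem:select}, every threshold contributes.

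\emph{Connectivity.} Let $(s,t)$ be a threshold. For small $\epsilon$, the graph $x(s+\epsilon)\cup y(t+\epsilon)$ is the union of the non-blocking graph $E=x(s-\epsilon)\cup y(t-\epsilon)$ and at most four short straight segments. The graph $E$ has at most two components, and meets the segments in a uniformly bounded number of components. By Lemma~\ref{lem:close}(2), all locations contributed by thresholds near $(s,t)$ are uniformly close.

For $c>1$ the threshold has $t<0$, so its locations are close to $x$ by \eqref{eq:nested}. For $c<-1$ they are close to $y$. Hence a uniform neighborhood of $\Ls(x,y)$ is connected and contains $x$ and $y$.

\emph{Thin triangles.} Let $(s,t)$ be a threshold for $x,y$, and put $A=x(s)$ and $B=y(t)$. If $A$ or $B$ is blocking, the locations at this threshold are close to $x$ or $y$. Otherwise let $u>0$ be least such that $A\cup z(u)$ or $B\cup z(u)$ is blocking. By symmetry, assume that $A\cup z(u)$ is. Then $(s,u)$ is a threshold for $x,z$.

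Lemma~\ref{lem:select} gives $B'\subseteq B$ and $C'\subseteq z(u)$ such that $A\cup B'$ and $A\cup C'$ are blocking $n_1$-graphs. For small $\epsilon$, let $e$ be the short segment swept out by $z$ between times $u-\epsilon$ and $u$. Put
\[E=B'\cup\overline{C'\sm e},\qquad L=A\cup e.\]
Since $E\subseteq B\cup z(u-\epsilon)$, it is not blocking. The numbers of components of $E$ and of $E\cap L$, and the number of edges of $L$, are uniformly bounded. Both $A\cup B'$ and $A\cup C'$ lie in $E\cup L$. By Lemma~\ref{lem:close}(2) their locations are uniformly close. Thus the locations contributed by $(s,t)$ are uniformly close to $\Ls(x,z)$.

\emph{Adjacent vertices.} After translating, it suffices to bound the diameter of $\Ls(1,a)$ for generators $a$. This set consists of locations of graphs in $K_0\cup aK_0$. For the finitely many $a\in F$, use \eqref{eq:nested}. For $a\in\Omega$, use Lemma~\ref{lem:close}(1) with $V=Z_1$ and $L=\emptyset$. For $a\in G_{Z_j}$, use it with $L=K_0$ and with $V$ a fixed half slightly larger than $Z_j$ whose boundary is transverse to $K_0$.

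Theorem~\ref{thm:guess} now applies to uniform neighborhoods of the sets $\Ls(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homeo}]
Hyperbolicity is Proposition~\ref{prop:finehyp}. Each $G_{Z_j}$ fixes an essential curve, so $\G^\dagger(S)$ dominates the fine curve graph. The group $\Homeo_0(S)$ has independent loxodromic elements on that graph \cite{BHW}, so its action on $\G^\dagger(S)$ is of general type. The last assertion follows from Proposition~\ref{prop:homeodom} and Lemma~\ref{lem:basic}(3).
\end{proof}

\section{Examples of the classification}

\begin{proof}[Proof of Corollary~\ref{cor:thick}]
By \cite[Theorem 2.25]{RV}, the graph is hyperbolic or relatively hyperbolic if its witnesses form an admissible system, and is thick otherwise. Apply Theorem~\ref{thm:main}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Let $\A$ consist of the subsurfaces other than pairs of pants whose complementary components all satisfy $|\chi|\le\frac12|\chi(S)|$, together with the pairs of pants containing such an annulus. This is an admissible system. Its walls are the multicurves in the statement, and $\Sf$ is the stated set of witnesses. The two sides of each wall lie in one orbit.

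Let $X$ be of general type. No $K_\rho$ is bounded: the closed surface has no punctures, and for the sphere they would all be bounded, making $\Mod(S)$ bounded. A co-connected subsurface with $|\chi|<\frac12|\chi(S)|$ is disjoint from a translate that is not its complement, so it is not a witness by Proposition~\ref{prop:adm}. It follows that $\Wit(X)\subseteq\A$. For each wall, either both sides are witnesses of $X$ or neither is. So each $P_i$ is bounded, horocyclic, or lineal, and $X$ is dominated by a standard space for $\A$. When $\chi(S)$ is odd there are no walls, and the first item follows.

Suppose one standard space for $\A$ dominates another. By Proposition~\ref{prop:hyp}, the same holds for their fillings. The horoball cannot dominate a line, having no loxodromic elements. Pseudo-Anosov maps on the two sides of a wall generate a copy of $\mathbb Z^2$, which acts metrically properly on the horoball by Theorem~\ref{thm:df}. It cannot act metrically properly on a line, so a line cannot dominate the horoball. Comparable lines are equivalent by Lemma~\ref{lem:basic}(5). So the two standard spaces are equivalent, and every standard space for $\A$ is maximal.

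It remains to count lines. Let $Z$ be a side of $m_i$, and let $s\in P_i$ exchange the sides. The stabilizer of $Z$ has an infinite-dimensional space of homogeneous quasimorphisms $q$ that are bounded linearly in terms of displacement in the curve graph of $Z$ \cite{BF}. The function $f\mapsto q(f)+q(sfs^{-1})$ is $P_i$-invariant on this index two subgroup, so it extends to a homogeneous quasimorphism on $P_i$. The extension agrees with $q$ on $\Gamma_Z$ and is bounded on $B_i$. If non-zero, it defines a line \cite[Lemma 4.15]{ABO}. The proof of Lemma~\ref{lem:basic}(5) shows that equivalent lines come from proportional quasimorphisms, so there are continuum many.
\end{proof}

\begin{example}[Forgetting punctures]
Forgetting all but four punctures of a sphere gives an action of its pure mapping class group on the Cayley graph of a free group of rank two. This action is maximal. Indeed, suppose a dominating action has $K_\rho$ unbounded for a fifth puncture $\rho$. Forget the punctures with bounded point-pushing subgroups. Choose two curves that cobound an annulus containing $\rho$ and that each separate the four chosen punctures into the same two pairs. Both twists are unbounded, so the two outer discs are witnesses. This contradicts Proposition~\ref{prop:adm}.
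\end{example}

\begin{example}[The fine curve graph]
On the torus, an essential curve is blocking. Its stabilizer is therefore bounded in $\G^\dagger(S)$ by Lemma~\ref{lem:stab}. The fine curve graph has one orbit of vertices and finitely many orbits of edges, so the two graphs are equivalent. Hence every general type action of the homeomorphism group of the torus is dominated by the fine curve graph or by the Cayley graph of $\mathrm{SL}_2(\mathbb Z)$.

In genus at least two, let $\A$ consist of $S$ and the complements of non-separating curves. No half lies in $\A$, so $\G^\dagger(S)$ dominates $\G_\A$. A homeomorphism that fixes a non-separating curve and is pseudo-Anosov on its complement is therefore loxodromic on $\G^\dagger(S)$, although it fixes a vertex of the fine curve graph.
\end{example}

\begin{thebibliography}{CCMT}
\bibitem[ABO]{ABO} C. Abbott, S. Balasubramanya, D. Osin, \emph{Hyperbolic structures on groups}, Algebr. Geom. Topol. 19 (2019).
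\bibitem[ABD]{ABD} C. Abbott, J. Behrstock, M. Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B 8 (2021).
\bibitem[AHO]{AHO} C. Abbott, D. Hume, D. Osin, \emph{Extending group actions on metric spaces}, J. Topol. Anal. 12 (2020).
\bibitem[AR]{AR} C. Abbott, A. Rasmussen, \emph{Largest hyperbolic actions and quasi-parabolic actions in groups}, arXiv:1910.14157.
\bibitem[BHS]{BHS17} J. Behrstock, M. Hagen, A. Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. 114 (2017).
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem[BF]{BF} M. Bestvina, K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).
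\bibitem[BHW]{BHW} J. Bowden, S. Hensel, R. Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Bow]{Bow} B. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. 269 (2014).
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CCMT]{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).
\bibitem[EK]{EK} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem[GM]{GM} D. Groves, J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).
\bibitem[HPW]{HPW} S. Hensel, P. Przytycki, R. Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015).
\bibitem[HQR]{HQR} C. Horbez, Y. Qing, K. Rafi, \emph{Big mapping class groups with hyperbolic actions: classification and applications}, J. Inst. Math. Jussieu 21 (2022).
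\bibitem[JL]{JL} Y. Jia, Y. Long, \emph{Fine projection complex and subsurface homeomorphisms with positive stable commutator length}, arXiv:2604.12974.
\bibitem[Kop]{Kop} M. Kopreski, \emph{Multiarc and curve graphs are hierarchically hyperbolic}, arXiv:2311.04356.
\bibitem[Kra]{Kra} I. Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. 146 (1981).
\bibitem[MM]{MM} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).
\bibitem[Ras]{Ras} A. Rasmussen, \emph{Uniform hyperbolicity of the graphs of nonseparating curves via bicorn curves}, Proc. Amer. Math. Soc. 148 (2020).
\bibitem[Rus]{Rus} J. Russell, \emph{From hierarchical to relative hyperbolicity}, Int. Math. Res. Not. (2022).
\bibitem[RV]{RV} J. Russell, K. M. Vokes, \emph{Thickness and relative hyperbolicity for graphs of multicurves}, arXiv:2010.06464.
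\bibitem[Vok]{Vok} K. M. Vokes, \emph{Hierarchical hyperbolicity of graphs of multicurves}, Algebr. Geom. Topol. 22 (2022).
\end{thebibliography}

\end{document}
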